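\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\defining}[1]{\textbf{#1}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\one}{\mathbf{1}}

\title{An Almost-tight Coefficient Lower Bound for\\ Bounded Degree Sum-of-Squares Refutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Sum-of-Squares refutation of degree $d$ is a solution of a semidefinite program of size $n^{O(d)}$, but its coefficients can be too large to write down. The examples in the literature need exponentially many bits, and this number does not grow with $d$. The general upper bound allows coefficients with $2^{O(n^d\log n)}$ digits. We show that the upper bound is close to the truth. For every sufficiently large fixed $d$, there are 3-CNF formulas with $n$ clauses that can be refuted in degree $d$, but only with coefficients that have $2^{n^{d/2-O(1)}}$ digits. Brute force needs only $2^{O(n)}$ bits, so this is a supercritical trade-off between degree and size. A bound of $2^{n^{\Omega(d)}}$ persists up to degree $n^{1/9}$. The construction adapts a recent idea from homomorphism counting: take a long chain of stages, each of which doubles the size of a witness, and compress it using coprime periods.
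\end{abstract}

\section{Introduction}

Take a CNF formula $F$ and write its clauses as polynomial equations over Boolean variables. If $-1$ is a sum of squares modulo these equations, then $F$ has no satisfying assignment. Such an identity is a \defining{Sum-of-Squares (SoS) refutation}. Every unsatisfiable 3-CNF formula with $n$ clauses has one with $2^{O(n)}$ bits, obtained by listing all assignments. The interest in SoS comes from refutations of small degree $d$, because these are the solutions of a semidefinite program of size $n^{O(d)}$ (see~\cite{FKP}). This bounds how many numbers a refutation has to contain. But how large can these numbers be?

O'Donnell~\cite{OD} raised the issue of bit complexity and gave a system whose degree-two proofs need doubly exponential coefficients. Raghavendra and Weitz~\cite{RW} obtained the same effect over Boolean variables. Hakoniemi~\cite{Hak} extended it to refutations of arbitrary degree with few monomials. These systems are not CNFs, and Hakoniemi asked whether CNFs can behave in this way. There are criteria that exclude large coefficients for several classes of constraints~\cite{RW,BMV}. For CNFs, G\"o\"os et al.~\cite{GHJ} proved a lower bound on coefficients in the weaker Sherali--Adams system, but their numbers have only polynomially many digits.

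All of these lower bounds on the number of digits are at most exponential in the input size, and none of them grows with the degree. The known upper bound is much larger. A feasible system of $M$ linear inequalities with $l$-bit integer coefficients on a positive semidefinite $N\times N$ matrix has a solution $X$ with $\log\|X\|\le l\,N^{O(\min\{M,N^2\})}$~\cite{PK}. A refutation of fixed degree $d$ is described by $O(n^d)$ linear equations. So if one exists, then one exists whose real coefficients have absolute value at most $2^{2^{O(n^d\log n)}}$. This leaves open whether the worst case depends on $d$ at all, and whether it can be worse than brute force. We answer both questions.

\begin{theorem}\label{thm:main}
There is a constant $\kappa$ such that, for every $d\ge\kappa$ and every sufficiently large $n$, some 3-CNF formula $F$ with at most $n$ clauses has the following properties.
\begin{enumerate}
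\item $F$ has an SoS refutation of degree at most $d$.
\item Every SoS refutation of $F$ of degree at most $n^{1/d}$ has a coefficient of absolute value at least
\[ 2^{2^{n^{d/2-\kappa}}}. \]
\end{enumerate}
\end{theorem}

The exponent of $n$ is optimal up to a factor of about two. To the best of our knowledge, no such bound was known even for general systems of quadratic equations. Restricting the degree thus pushes the size far above its unrestricted worst case. Trade-offs of this kind are called \defining{supercritical}~\cite{Raz}, and examples that are supercritical in the size of the formula have recently been found for resolution and cutting planes~\cite{RFJNP,GMRS}. At the cost of a constant factor in the exponent, our trade-off holds in a wider range, and $d$ may grow with $n$.

\begin{theorem}\label{thm:robust}
There is a constant $\kappa$ such that, for every sufficiently large $n$ and every $d$ with $\kappa\le d\le n^{1/10}$, some 3-CNF formula with at most $n$ clauses has an SoS refutation of degree at most $d$, while every SoS refutation of degree at most $n^{1/9}$ has a coefficient of absolute value at least $2^{2^{n^{d/7}}}$.
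\end{theorem}

For $d=\lfloor n^{1/10}\rfloor$, the number of \emph{bits} is doubly exponential. A standard substitution removes the reference to degree.

\begin{corollary}\label{cor:monomials}
For every sufficiently large fixed $d$, there are 6-CNF formulas with $O(n)$ clauses that have SoS refutations with $n^{O(d)}$ monomials, but for which every SoS refutation with at most $2^{n^{1/10}}$ monomials has bit-size $2^{\Omega(n^{d/7})}$.
\end{corollary}

In particular, these formulas exhibit the phenomenon that Hakoniemi asked about for SoS.

We follow a plan of Lichter and Vinall-Smeeth~\cite{LV}. They show that a graph of treewidth $k$ which distinguishes two $n$-vertex graphs by homomorphism counts may need $2^{\Omega(n^{k/2})}$ vertices. Their instances consist of $h$ stages. Consecutive stages are joined by a crossing, which doubles the size of every witness. The stages are then compressed, as in~\cite{GLNS}, by recording their indices only modulo $k$ coprime integers, so that $h$ becomes a large power of the input size. In multiplicative notation, a crossing says that the value of a stage is the product of two values of the previous stage. If we replace signs by real numbers and identify the two factors, it becomes $q_{t+1}=q_t^2$. This is the repeated squaring behind the examples in~\cite{OD,RW,Hak}, and what doubles is now the number of digits. Our task is therefore to compress about $n^{d/2}$ squarings into $n$ clauses.

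The analysis in~\cite{GLNS,LV} is specific to parities, so we need different tools for two problems. First, the formula has to hold many more real numbers than it has variables. We represent $q_t$ as the difference between the numbers of positive and negative \emph{tokens} on level $t$. There are far fewer tokens than levels, and the differences are integers. We show that low-degree SoS nevertheless cannot exclude that $q_t=2^{-2^t}$ holds for all $t$ at once. Second, the formula has no room for $h$ equations. We add up their squares. Because levels are stored by their residues, the sum collapses to a count over quadruples of tokens, and one bijection certifies this count.

\paragraph{Structure of the paper.}
Section~\ref{sec:prelim} contains preliminaries. Section~\ref{sec:sym} proves a lemma on symmetrized squares, which we apply to each of the two problems above. Section~\ref{sec:chain} defines our formulas, the \emph{compressed squaring chains}, and refutes them in low degree. Section~\ref{sec:lower} proves the lower bound and deduces the results stated above.

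\section{Preliminaries}\label{sec:prelim}

Logarithms are binary, $0\in\NN$, and $[k]=\{1,\dots,k\}$. For a vector $\bar\alpha$ of natural numbers, $|\bar\alpha|$ is the sum of its entries. For a real polynomial $f$, let $\|f\|$ be the sum of the absolute values of its coefficients. The falling factorial is $(y)_i=y(y-1)\cdots(y-i+1)$.

\paragraph{Sum-of-Squares.}
For a clause $C$, let $\widetilde C$ be the product of $1-x$ over its positive literals $x$ and of $x$ over its negative literals $\neg x$. On Boolean points, $\widetilde C$ is the indicator of violating $C$. An \defining{SoS refutation} of a CNF formula $F$ is an identity of real polynomials
\begin{equation}\label{eq:sos}
-1=\sum_i f_i^2+\sum_{C\in F} g_C\,\widetilde C+\sum_x g_x\,(x^2-x).
\end{equation}
Its \defining{degree} is the largest degree of a summand. The $g_C$ are its \defining{clause multipliers}. Its monomials are those of the $f_i$, $g_C$ and $g_x$, counted with multiplicity. If all coefficients are rational, its \defining{bit-size} is the length of these polynomials with coefficients written as binary fractions. The large coefficients that we find always lie in a clause multiplier, so it does not matter how the squares are represented.

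\paragraph{Congruences.}
We write $f\equiv_d f'$ \defining{modulo $F$} if $f-f'$ is a sum of polynomials $g_C\widetilde C$ and $g_x(x^2-x)$, each of degree at most $d$. This implies $fg\equiv_{d+\deg g}f'g$ for all $g$. It also implies that $f$ and $f'$ agree on every satisfying assignment of $F$. If $f$ has degree at most $d$ and vanishes on all Boolean points, then $f\equiv_d0$, by repeatedly replacing $x^2$ with $x$.

\paragraph{Equations and Gadgets.}
Let $f$ be a polynomial of degree at most two in at most three variables. To \defining{add the equation} $f=0$ to a formula means to add, for each Boolean assignment $\alpha$ to these variables with $f(\alpha)\ne0$, the clause $C_\alpha$ that excludes $\alpha$. Since $f=\sum_\alpha f(\alpha)\widetilde{C_\alpha}$ on Boolean points, we get $f\equiv_30$. We use two gadgets, each with fresh variables.
\begin{itemize}
\item The \defining{sum gadget} for $v_1+\dots+v_r=u$, where $u$ is a variable or the constant $1$, consists of the equations $\sigma_0=0$, $\sigma_i=\sigma_{i-1}+v_i$ for $i\in[r]$, and the \defining{final equation} $\sigma_r=u$. It gives $v_1+\dots+v_r\equiv_3u$.
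\item The \defining{product gadget} for a monomial $v_1\cdots v_r$ consists of the equations $\pi_0=1$ and $\pi_i=\pi_{i-1}v_i$ for $i\in[r]$. Its \defining{output} $\pi_r$ satisfies $\pi_r\equiv_{r+2}v_1\cdots v_r$.
\end{itemize}

\paragraph{Extrapolation.}
We need the following standard estimate.

\begin{lemma}\label{lem:extra}
Let $r$ be a polynomial of degree at most $d$ in $N$ variables and let $\bar a\in\RR^N$. Suppose that $|r(\bar a+\bar\alpha)|\le\mu$ for all $\bar\alpha\in\NN^N$ with $|\bar\alpha|\le d$. If $Y\ge1$ and $\|\bar y-\bar a\|_\infty\le Y$, then
\[ |r(\bar y)|\le\bigl(2(N+1)Y\bigr)^d\mu. \]
In particular, $r$ is determined by its values at the points $\bar a+\bar\alpha$.
\end{lemma}
\begin{proof}
Newton's formula expresses $r(\bar y)$ as the sum, over all $|\bar\alpha|\le d$, of the $\bar\alpha$-th forward difference of $r$ at $\bar a$ times $\prod_e\binom{y_e-a_e}{\alpha_e}$. There are at most $(N+1)^d$ summands, and each difference is at most $2^d\mu$ in absolute value. Finally, $|\binom yi|\le Y^i$ whenever $|y|\le Y$, because $|y-j|/(j+1)\le Y$ for all $j\ge0$.
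\end{proof}

\section{Symmetrizing Squares}\label{sec:sym}

This section makes sense of a random arrangement in which a symbol occurs a fractional, or even negative, number of times. For a binary alphabet, this is the symmetrization of Minsky and Papert~\cite{MP}, which underlies Grigoriev's lower bound for knapsack~\cite{Gri}. Lemma~\ref{lem:squares} is a version for larger alphabets of a theorem of Blekherman (see~\cite{LPWY}), and it is close in spirit to Potechin's use of symmetry~\cite{Pot}. We include a direct proof.

An \defining{array} consists of finitely many \defining{boxes}. Each box $\beta$ has $K_\beta$ \defining{cells} and a finite alphabet $\Sigma_\beta$, one symbol of which is called \defining{blank}. The alphabets are disjoint, and $\Sigma$ is their union. A \defining{filling} gives every cell a symbol from the alphabet of its box. Let $\Omega$ be the set of fillings. For a partial filling $\rho$, the vector $\bar\nu(\rho)\in\NN^\Sigma$ records how often each symbol occurs, $|\rho|_\beta$ is the number of filled cells in box $\beta$, and $\one_\rho$ is the indicator of the fillings extending $\rho$.

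A \defining{count vector} is a vector $\bar c\in\RR^\Sigma$ with $\sum_{e\in\Sigma_\beta}c_e=K_\beta$ for all $\beta$. It is \defining{proper} if $\bar c\in\NN^\Sigma$. The non-blank entries of a count vector can be chosen freely and determine the others. A polynomial in $\bar c$ is a polynomial in these free entries. For $\bar\nu\in\NN^\Sigma$ we set $(\bar c)_{\bar\nu}:=\prod_e(c_e)_{\nu_e}$.

We also allow a second array with set of fillings $\Omega'$. It is not symmetrized and may have no cells. A function on $\Omega'\times\Omega$ has \defining{degree} at most $d$ if it is a sum of functions that each depend on at most $d$ cells. A function $\psi(\omega',\bar c)$ has degree at most $d$ if it is a sum of products $\varphi(\omega')r(\bar c)$, where $r$ is a polynomial and $\deg\varphi+\deg r\le d$. The \defining{symmetrization} of $f\colon\Omega'\times\Omega\to\RR$ is
\begin{equation}\label{eq:sym}
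\Sym f(\omega',\bar c):=\sum_{\omega\in\Omega}f(\omega',\omega)\,\frac{(\bar c)_{\bar\nu(\omega)}}{\prod_\beta K_\beta!}.
\end{equation}

\begin{lemma}\label{lem:sym}
\leavevmode
\begin{enumerate}
\item[(a)] $\Sym\one_\rho=(\bar c)_{\bar\nu(\rho)}/\prod_\beta(K_\beta)_{|\rho|_\beta}$. In particular, $\Sym1=1$, and $\Sym$ does not increase the degree.
\item[(b)] If $\bar c$ is proper, then $\Sym f(\omega',\bar c)$ is the average of $f(\omega',\omega)$ over all $\omega$ with $\bar\nu(\omega)=\bar c$.
\item[(c)] If $r$ is a polynomial and $\deg f+\deg r\le K_\beta$ for all $\beta$, then $\Sym\bigl(f\cdot r(\bar\nu(\omega))\bigr)=r(\bar c)\Sym f$.
\end{enumerate}
\end{lemma}
\begin{proof}
For total fillings, (a) is the definition. If $\rho$ leaves a cell of box $\beta$ empty, we sum over the symbols of this cell and use $\sum_{e\in\Sigma_\beta}(c_e-\nu_e(\rho))=K_\beta-|\rho|_\beta$. This gives (a) by downward induction.

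If $\bar c$ is proper, then $(\bar c)_{\bar\nu(\omega)}\neq0$ forces $\bar\nu(\omega)\le\bar c$ and hence $\bar\nu(\omega)=\bar c$. The remaining weights are equal and sum to one, which proves (b).

For fixed $\omega'$, both sides of (c) are polynomials of degree at most $\min_\beta K_\beta$. They agree on proper count vectors by (b), so they are equal by Lemma~\ref{lem:extra}.
\end{proof}

\begin{lemma}[Square Lemma]\label{lem:squares}
Let $f$ have degree at most $d$, and let $K_\beta\ge2d$ for all $\beta$. Then $\Sym(f^2)$ is a finite sum of terms
\[ (\bar c)_{\bar\nu}\cdot\psi(\omega',\bar c)^2\qquad\text{with }\bar\nu\in\NN^\Sigma\text{ and }|\bar\nu|+2\deg\psi\le2d. \]
\end{lemma}
\begin{proof}
We use induction on $d$. For $d=0$, the function $f$ is constant. Let $d\ge1$. By Lemma~\ref{lem:extra}, it suffices to find a sum of this form that agrees with $\Sym(f^2)$ on proper count vectors.

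Let $\tau$ range over the transpositions of two cells in a common box of the symmetrized array. They act on functions on $\Omega'\times\Omega$ and preserve degree. The orbits of the group they generate are the sets on which $\omega'$ and $\bar\nu(\omega)$ are fixed. The operator $\Delta:=\sum_\tau(\mathrm{id}-\tau)$ is symmetric and acts on each orbit separately. On each orbit,
\[ \langle\varphi,\Delta\varphi\rangle=\tfrac12\sum_\tau\langle\varphi-\tau\varphi,\varphi-\tau\varphi\rangle. \]
So $\Delta$ is positive semidefinite, and its kernel consists of the functions that are constant on orbits.

Choose a real polynomial $P$ with $P(\lambda)=\lambda^{-1/2}$ for every positive eigenvalue $\lambda$ of $\Delta$. Then $\varphi:=P(\Delta)f$ has degree at most $d$. On each orbit, $\langle\varphi,\Delta\varphi\rangle$ is the squared distance of $f$ from its mean. By Lemma~\ref{lem:sym}(b), for proper $\bar c$ we get
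\[ \Sym(f^2)=(\Sym f)^2+\tfrac12\sum_\tau\Sym\bigl((\varphi-\tau\varphi)^2\bigr). \]
The first summand has the required form.

Fix $\tau$, exchanging two cells of box $\beta$. Write $\varphi$ as a sum of functions that each depend on at most $d$ cells. Those that involve neither of the two cells cancel in $\varphi-\tau\varphi$. So if we put symbols $e,e'$ into the two cells, then $\varphi-\tau\varphi$ becomes a function $\varphi_{e,e'}$ of degree at most $d-1$. Let $\bar\epsilon$ be the sum of the unit vectors for $e$ and $e'$, and let $\Sym'$ be the symmetrization for the array without the two cells. Conditioning on the contents of these cells gives
\[ \Sym\bigl((\varphi-\tau\varphi)^2\bigr)(\omega',\bar c)=\sum_{e,e'\in\Sigma_\beta}\frac{(\bar c)_{\bar\epsilon}}{(K_\beta)_2}\,\Sym'(\varphi_{e,e'}^2)(\omega',\bar c-\bar\epsilon). \]
Here $(\bar c)_{\bar\epsilon}=0$ whenever $\bar c-\bar\epsilon$ is not proper. The inductive hypothesis applies to each $\varphi_{e,e'}$. Since $(\bar c)_{\bar\epsilon}\,(\bar c-\bar\epsilon)_{\bar\nu}=(\bar c)_{\bar\epsilon+\bar\nu}$ and $|\bar\epsilon|=2$, the resulting terms have the required form, once positive constants are moved into the squares.
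\end{proof}

\section{Compressed Squaring Chains}\label{sec:chain}

Fix a sufficiently large integer $p$ and positive integers $k\le\sqrt p$ and $D\le p$. We define a formula $F$ that can be refuted in degree about $2k$ and needs large coefficients up to degree $D$. Constants hidden in $O(\cdot)$ are absolute in this and the next section, until we choose the parameters at the very end.

By the prime number theorem, there are distinct primes $p_1,\dots,p_k\in(p/2,p]$. Set
\[ h:=p_1\cdots p_k,\qquad D_1:=16D,\qquad t_0:=\lceil4\log p\rceil,\qquad m:=2D_1(t_0+3). \]
The \defining{levels} are the elements of $\ZZ_h$, which we identify with $0,\dots,h-1$. The formula will express that certain numbers $q_t$ satisfy
\[ q_0=\tfrac12,\qquad q_{t+1}=q_t^2\ \ (0\le t\le h-2),\qquad q_{h-1}=0. \]
The numbers $\theta_t:=2^{-2^t}$ satisfy all of these equations except the last, which they miss by very little. In this section, $\equiv$ abbreviates $\equiv_{2k+O(1)}$.

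\subsection{Tokens and the Compression}

There are $m$ \defining{positive tokens} and $m$ \defining{negative tokens}. Let $s_j\in\{1,-1\}$ be the sign of token $j$. The variable $z_j$ says that $j$ is active, and we set $\hat z_j:=s_jz_j$. For $i\in[k]$ and $a\in\ZZ_{p_i}$, the variable $x_{j,i,a}$ says that the level of $j$ is $a$ modulo $p_i$. For tokens $j,j'$ and $\delta\in\{0,1\}$, the variable $y^\delta_{j,j',i}$ says that the level of $j'$ equals the level of $j$ plus $\delta$ modulo $p_i$. The formula $F_0$ consists of the following, for all choices of the indices:
\begin{enumerate}
\item[(T1)] the sum gadget for $\sum_a x_{j,i,a}=1$;
\item[(T2)] the equation $x_{j,i,a}\,(y^\delta_{j,j',i}-x_{j',i,a+\delta})=0$;
\item[(T3)] the product gadget for $\prod_i y^\delta_{j,j',i}$, whose output we call $y^\delta_{j,j'}$.
\end{enumerate}
No variable of $F_0$ belongs to a particular level. Levels appear only through the polynomials
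\begin{align*}
X_{j,t}&:=\prod_{i\in[k]}x_{j,i,\,t\bmod p_i}, & q_t&:=\sum_j\hat z_jX_{j,t},\\
Q_t&:=\sum_{j,j'}\hat z_j\hat z_{j'}\,y^0_{j,j'}X_{j,t}, & R_t&:=q_{t+1}-Q_t,
\end{align*}
where $t\in\ZZ_h$. They have degree at most $k+3$. The polynomial $Q_t$ is a substitute for $q_t^2$ of about half the degree. Finally, set
\begin{align*}
W&:=\sum_{j_1,j_2}\hat z_{j_1}\hat z_{j_2}\,y^0_{j_1,j_2}
-2\sum_{j_1,j_2,j_3}\hat z_{j_1}\hat z_{j_2}\hat z_{j_3}\,y^0_{j_1,j_2}y^1_{j_1,j_3}\\
&\qquad+\sum_{j_1,\dots,j_4}\hat z_{j_1}\hat z_{j_2}\hat z_{j_3}\hat z_{j_4}\,y^0_{j_1,j_2}y^0_{j_3,j_4}y^0_{j_1,j_3},\\[1ex]
G&:=W-R_{h-1}^2+(2q_0-1)^2+q_{h-1}^2.
\end{align*}
The polynomial $G$ is a sum of $O(m^4)$ monomials with coefficients $\pm1$, if we allow repetitions. Each of them has degree at most $2k+6$ and mentions at most four tokens. The next lemma says that this short polynomial expresses the whole chain.

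\begin{lemma}\label{lem:chain}
Modulo $F_0$, we have $Q_t\equiv q_t^2$ for all $t$, and
\[ G\equiv(2q_0-1)^2+\sum_{t=0}^{h-2}R_t^2+q_{h-1}^2. \]
\end{lemma}
\begin{proof}
In $X_{j,t}\,y^0_{j,j'}$, expand $y^0_{j,j'}$ by (T3) and then apply (T2) for one $i$ at a time. This gives $X_{j,t}\,y^0_{j,j'}\equiv X_{j,t}X_{j',t}$, and hence $Q_t\equiv q_t^2$.

Summing (T2) over $a$ and using (T1) gives $y^\delta_{j,j',i}\equiv_4\sum_ax_{j,i,a}x_{j',i,a+\delta}$. By the Chinese remainder theorem,
\[ \sum_{t\in\ZZ_h}X_{j,t}X_{j',t+\delta}=\prod_{i\in[k]}\ \sum_{a\in\ZZ_{p_i}}x_{j,i,a}x_{j',i,a+\delta}\equiv\prod_{i\in[k]}y^\delta_{j,j',i}\equiv y^\delta_{j,j'}, \]
where again we replace one factor at a time. Now expand
\[ \sum_{t\in\ZZ_h}R_t^2=\sum_tq_t^2-2\sum_tQ_tq_{t+1}+\sum_tQ_t^2. \]
Every term on the right is a product $X_{j,t}X_{j',t+\delta}$ times a monomial of degree at most six that does not depend on $t$. Summing over $t$ first turns the three sums into the three sums of $W$. Thus $W\equiv\sum_{t\in\ZZ_h}R_t^2$, and the lemma follows.
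\end{proof}

\subsection{The Counter}

It remains to express $G=0$ by clauses, for which we use the usual encoding of a bijection. Write
\[ G=\sum_{e\in I^+}M_e-\sum_{e\in I^-}M_e \]
with monomials $M_e$ as above and disjoint index sets. By adding cancelling pairs $1-1$, we ensure that $K:=|I^-|\ge4D+1$. The set $I:=I^+\cup I^-$ has size $O(m^4)$. The \defining{compressed squaring chain} $F$ consists of $F_0$ and the following:
\begin{enumerate}
\item[(C1)] for each $e\in I$, a product gadget for $M_e$ with output $o_e$, and the equation $u_e=o_e$ if $e\in I^+$, or $u_e=1-o_e$ if $e\in I^-$;
\item[(C2)] for each $\ell\in[K]$, the sum gadget for $\sum_{e\in I}w_{\ell,e}=1$;
\item[(C3)] for each $e\in I$, the sum gadget for $\sum_{\ell\in[K]}w_{\ell,e}=u_e$.
\end{enumerate}
Here the $u_e$ and $w_{\ell,e}$ are new variables. By (C1) we have $\sum_eu_e-K\equiv G$. By (C2) and (C3) we have $\sum_eu_e\equiv_3K$. So $G\equiv0$ modulo $F$.

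\begin{lemma}\label{lem:size}
$F$ is a 3-CNF formula with $O\bigl(kp(D\log p)^2+(D\log p)^8\bigr)$ clauses.
\end{lemma}
\begin{proof}
There are $O(kpm^2)$ clauses in $F_0$, $O(km^4)$ in (C1), and $O(m^8)$ in (C2) and (C3). Since $k\le p$, we have $km^4\le kpm^2+m^8$. Finally, $m=O(D\log p)$.
\end{proof}

\subsection{Inconsistency of the Formula}

\begin{lemma}\label{lem:upper}
There is an absolute constant $\kappa_0\in\NN$ such that $F$ has an SoS refutation of degree at most $2k+\kappa_0$. It has rational coefficients and $O(h)$ squares.
\end{lemma}
\begin{proof}
Let $Y_0:=2q_0-1$, let $Y_{t+1}:=R_t$ for $0\le t\le h-2$, and let $Y_h:=-q_{h-1}$. By Lemma~\ref{lem:chain} and $G\equiv0$, we have $\sum_{t=0}^hY_t^2\equiv0$.

Set $\varepsilon_t:=q_t-\theta_t$. Then $\varepsilon_0=Y_0/2$ and $\varepsilon_{h-1}=-Y_h-\theta_{h-1}$. Since $Q_t\equiv q_t^2$ and $\theta_{t+1}=\theta_t^2$,
\[ \varepsilon_{t+1}\equiv Y_{t+1}+\varepsilon_t^2+2\theta_t\varepsilon_t\qquad(0\le t\le h-2). \]
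We substitute these congruences into one another, always for the linear occurrence of $\varepsilon_t$. This multiplies them only by constants, and it yields
\[ -\theta_{h-1}\equiv\sum_{t=0}^h\lambda_tY_t+S. \]
Here the $\lambda_t$ are positive rationals, and $S$ is a combination of the $\varepsilon_t^2$ with positive rational weights. Let $\xi:=\theta_{h-1}/\sum_t\lambda_t^2$. Adding $\frac1{2\xi}\sum_tY_t^2\equiv0$ and completing the squares gives
\[ -\frac{\theta_{h-1}}2\equiv\frac1{2\xi}\sum_{t=0}^h(Y_t+\xi\lambda_t)^2+S. \]
Multiply by $2/\theta_{h-1}$ and write each weight as a sum of four rational squares. All squares have degree at most $2k+6$.
\end{proof}

\section{The Lower Bound}\label{sec:lower}

We construct a linear functional that behaves like the expectation over satisfying assignments of $F$, up to an error of roughly $\theta_h=2^{-2^h}$. A refutation has to amplify this error to $1$. We first define the functional on the tokens, where it gives $q_t$ the value $\theta_t$ and is exactly non-negative on squares. We then extend it to the counter, which is where the error enters. Throughout, $\Gamma$ denotes a quantity of size at most $2^{p^{O(1)}}$, whose value may change from one occurrence to the next.

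\subsection{Fractional Numbers of Tokens}

The \defining{token array} has two boxes with $m$ cells each. The cells are the positive and the negative tokens, respectively. The alphabets consist of a blank and the symbols $t^+$, respectively $t^-$, for $t\in\ZZ_h$. Let $\Omega_1$ be its set of fillings.

A filling describes the following situation. A token with symbol $t^\pm$ is active and has level $t$. A blank token is inactive and has level $0$. Giving all variables their intended meaning, we obtain a satisfying assignment of $F_0$ and (C1). So these variables become Boolean functions on $\Omega_1$, each depending on at most four cells. As functions on $\Omega_1$, we have $q_t=\nu_{t^+}-\nu_{t^-}$, and by Lemma~\ref{lem:chain},
\begin{equation}\label{eq:G}
\sum_{e\in I}u_e-K=G=(2q_0-1)^2+\sum_{t=0}^{h-2}(q_{t+1}-q_t^2)^2+q_{h-1}^2.
\end{equation}

Suppose that we simply placed $\theta_t$ positive tokens on level $t$. Then two given tokens would both be on this level with a negative probability, proportional to $\theta_t(\theta_t-1)$. We repair this by adding random pairs of tokens of opposite signs. They do not change $q_t$, and their contribution outweighs the negative one as soon as $\theta_t$ is small.

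\begin{lemma}\label{lem:tokens}
There is a linear functional $E$ on the functions $\varphi\colon\Omega_1\to\RR$ such that
\begin{enumerate}
\item[(a)] $E(1)=1$ and $|E(\varphi)|\le\Gamma\max|\varphi|$;
\item[(b)] $E(G\varphi)=\theta_hE(\varphi)$ if $\deg\varphi\le D_1$;
\item[(c)] $E(\varphi^2)\ge0$ if $\deg\varphi\le D_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Define $\bar b^0\in\NN^h$ by $b^0_t:=2D_1$ for $t<t_0$ and $b^0_t:=0$ otherwise. Let
\[ \mathcal B:=\{\bar b^0+\bar\alpha\mid\bar\alpha\in\NN^h,\ |\bar\alpha|\le3D_1\},\qquad\text{so that }|\mathcal B|\le(h+1)^{3D_1}. \]
For $\bar b\in\RR^h$, let $\bar c(\bar b)$ be the count vector with $c_{t^+}=b_t+\theta_t$ and $c_{t^-}=b_t$. If $\bar b\in\mathcal B$, then both blank entries are at least $m-2D_1t_0-3D_1-1\ge2D_1$, because $\sum_t\theta_t\le1$. So all entries lie in $[0,m]$. Define
\[ E(\varphi):=\frac1{|\mathcal B|}\sum_{\bar b\in\mathcal B}\Sym\varphi\,(\bar c(\bar b)). \]

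We have $E(1)=1$ by Lemma~\ref{lem:sym}(a). The sum in~\eqref{eq:sym} has $(h+1)^{2m}$ terms, with weights of absolute value at most $m^{2m}$. This proves (a).

By~\eqref{eq:G}, $G$ is a polynomial of degree four in $\bar\nu(\omega)$. At $\bar c(\bar b)$, each $q_t$ takes the value $\theta_t$, so this polynomial takes the value $\theta_{h-1}^2=\theta_h$. As $D_1+4\le m$, Lemma~\ref{lem:sym}(c) proves (b).

For (c) we apply the Square Lemma, which is possible since $m\ge2D_1$. It then suffices to show that
\begin{equation}\label{eq:positive}
\sum_{\bar b\in\mathcal B}(\bar c(\bar b))_{\bar\nu}\;r(\bar b)^2\ge0
\end{equation}
for every $\bar\nu$ with $|\bar\nu|\le2D_1$ and every polynomial $r$ of degree at most $D_1$. Set $a_t:=\max\{b^0_t,\nu_{t^+},\nu_{t^-}\}$. Call $\bar b\in\mathcal B$ \emph{good} if $\bar b\ge\bar a$ in every entry, and \emph{bad} otherwise.

If $\bar b$ is good, then $c_e(\bar b)\ge\nu_e$ for every symbol $e$, including the blanks. Hence $(\bar c(\bar b))_{\bar\nu}\ge1$. Since $|\bar a-\bar b^0|\le2D_1$, all points $\bar a+\bar\alpha$ with $\bar\alpha\in\NN^h$ and $|\bar\alpha|\le D_1$ lie in $\mathcal B$ and are good. Let $\mu$ be the maximum of $|r|$ on these points. The good points then contribute at least $\mu^2$ to~\eqref{eq:positive}.

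If $\bar b$ is bad, then $b_t<\max\{\nu_{t^+},\nu_{t^-}\}\le2D_1$ for some $t$, and necessarily $t\ge t_0$. So one of the factors of $(\bar c(\bar b))_{\bar\nu}$ is $\theta_t$ or $0$. All factors have absolute value at most $m$, and therefore $|(\bar c(\bar b))_{\bar\nu}|\le\theta_{t_0}m^{2D_1}$. By Lemma~\ref{lem:extra}, $|r(\bar b)|\le(2(h+1)m)^{D_1}\mu$. The total contribution of the bad points thus has absolute value at most
\[ |\mathcal B|\cdot\theta_{t_0}m^{2D_1}\cdot(2(h+1)m)^{2D_1}\mu^2\le\theta_{t_0}\,(2(h+1)m)^{5D_1}\mu^2. \]
Now $5D_1\log(2(h+1)m)=O(p^{3/2}\log p)$, whereas $\log(1/\theta_{t_0})=2^{t_0}\ge p^4$. For large $p$, the bad points therefore contribute at most $\mu^2$ in absolute value. This proves~\eqref{eq:positive}.
\end{proof}

\subsection{Extending to the Counter}

The \defining{counter array} has one box with cells $[K]$ and alphabet $I\cup\{\bot\}$, where $\bot$ is the blank. Let $\Omega_2$ be its set of fillings. We interpret $w_{\ell,e}$ as the indicator that cell $\ell$ holds $e$. We interpret the auxiliary variables of (C2) and (C3) as the corresponding partial sums. Every variable of $F$ is now a function on $\Omega_1\times\Omega_2$ of degree at most four, with values in $[0,K]$. Hence a polynomial $f$ of degree $d\le D$ becomes a function of degree at most $4d$ with $|f|\le K^D\|f\|$.

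From now on, $\Sym$ symmetrizes the counter array, and $\Omega_1$ plays the role of $\Omega'$. For $\omega_1\in\Omega_1$, let $\bar u(\omega_1)$ be the count vector with $c_e=u_e(\omega_1)$ for $e\in I$. By~\eqref{eq:G}, its blank entry is $c_\bot=-G(\omega_1)$. For a function $\psi(\omega_1,\bar c)$, write $\psi[\bar u]$ for the function $\omega_1\mapsto\psi(\omega_1,\bar u(\omega_1))$. This substitution multiplies the degree by at most four. Define
\[ L(f):=E\bigl((\Sym f)[\bar u]\bigr). \]

Call $(\omega_1,\omega_2)$ \defining{admissible} if every $e\in I$ occurs at most $u_e(\omega_1)$ times in $\omega_2$. All other points have weight zero in~\eqref{eq:sym} when $\bar c=\bar u(\omega_1)$. So $L(f)$ depends only on the values of $f$ at admissible points. At these points all variables of $F$ are Boolean, and all equations hold except possibly the final equations of (C2) and (C3).

\begin{lemma}\label{lem:functional}
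We have $L(1)=1$. Moreover,
\begin{enumerate}
\item[(a)] $L(f^2)\ge-\Gamma\theta_h\|f\|^2$ for every polynomial $f$ of degree at most $D/2$;
\item[(b)] $|L(g\,\widetilde C)|\le\Gamma\theta_h\|g\|$ for every clause $C\in F$ and every polynomial $g$ of degree at most $D$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first assertion is clear. For the others, we show that anything divisible by the number of blanks is negligible.

\begin{claim}\label{claim:blank}
Let $\psi(\omega_1,\bar c)$ have degree at most $4D$. Suppose that $|c_\bot\psi|\le\mu$ for all $\omega_1$ and all proper $\bar c$. Then $|E((c_\bot\psi)[\bar u])|\le\Gamma\theta_h\mu$.
\end{claim}
\begin{proof}[Proof of the claim]
If the non-blank entries of $\bar c$ are natural numbers with sum at most $4D$, then $c_\bot\ge K-4D\ge1$, and so $|\psi|\le\mu$. The non-blank entries of $\bar u$ are Boolean. Hence Lemma~\ref{lem:extra} gives $|\psi[\bar u]|\le(2(|I|+1))^{4D}\mu\le\Gamma\mu$. The function $\psi[\bar u]$ has degree at most $16D=D_1$. By Lemma~\ref{lem:tokens}(b),
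\[ E((c_\bot\psi)[\bar u])=-E(G\cdot\psi[\bar u])=-\theta_hE(\psi[\bar u]), \]
and Lemma~\ref{lem:tokens}(a) proves the claim.
\end{proof}

We prove (a). As a function, $f$ has degree at most $2D$. By the Square Lemma, $\Sym(f^2)$ is a sum of terms $(\bar c)_{\bar\nu}\psi^2$ with $|\bar\nu|+2\deg\psi\le4D$.

First consider a term with $\nu_\bot=0$. The function $(\bar u)_{\bar\nu}$ is zero or a product of some of the $u_e$, so it equals its own square. After substituting $\bar u$, the term is therefore the square of $(\bar u)_{\bar\nu}\,\psi[\bar u]$. This function has degree at most $4(|\bar\nu|+\deg\psi)\le D_1$. So the contribution of the term is non-negative by Lemma~\ref{lem:tokens}(c).

The terms with $\nu_\bot\ge1$ add up to $c_\bot\psi'$ for some $\psi'$ of degree at most $4D$. At proper count vectors, every term of the decomposition is non-negative. So at these vectors,
\[ 0\le c_\bot\psi'\le\Sym(f^2)\le K^{2D}\|f\|^2, \]
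where the last step is Lemma~\ref{lem:sym}(b). Now (a) follows from Claim~\ref{claim:blank}.

We prove (b). As a function, $g$ has degree at most $4D$. If $C$ does not come from a final equation of (C2) or (C3), then $\widetilde C$ vanishes at admissible points and $L(g\widetilde C)=0$.

The final equation of (C3) for $e$ says $\sigma=u_e$, where the variable $\sigma$ is interpreted as $\nu_e(\omega_2)$. It has two clauses, with polynomials $\sigma(1-u_e)$ and $(1-\sigma)u_e$. At admissible points, the first vanishes and the second equals $u_e-\nu_e$. Since $4D+1\le K$, Lemma~\ref{lem:sym}(c) gives
\[ \Sym(g\,(u_e-\nu_e))=(u_e-c_e)\Sym g. \]
This vanishes when we substitute $\bar u$ for $\bar c$.

The final equation of (C2) for $\ell$ has one clause $C$, and $\widetilde C$ is the indicator that cell $\ell$ is blank. So $g\widetilde C$ is a sum of products $\varphi(\omega_1)\one_\rho$ with $\rho(\ell)=\bot$ and $\deg\varphi+|\bar\nu(\rho)|\le4D+1$. By Lemma~\ref{lem:sym}(a), we have $\Sym(g\widetilde C)=c_\bot\psi$ for some $\psi$ of degree at most $4D$. By Lemma~\ref{lem:sym}(b), it is bounded by $K^D\|g\|$ at proper count vectors. Claim~\ref{claim:blank} completes the proof.
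\end{proof}

\subsection{Lower Bound Proof}

\begin{lemma}\label{lem:lower}
In every SoS refutation of $F$ of degree at most $D$, some clause multiplier has a coefficient of absolute value at least $2^{2^{h-1}}$.
\end{lemma}
\begin{proof}
Consider a refutation~\eqref{eq:sos}, and let $A$ be the largest absolute value of a coefficient of a clause multiplier. The formula has $p^{O(1)}$ variables and clauses, so there are at most $\Gamma$ monomials of degree at most $D$. Hence $\sum_C\|g_C\|\le\Gamma A$.

Replace each $f_i$ by the multilinear polynomial that agrees with it on Boolean points. On these points we still have
\begin{equation}\label{eq:cube}
-1=\sum_if_i^2+\sum_Cg_C\widetilde C,
\end{equation}
and so $\sum_if_i^2\le\Gamma A$ there. By M\"obius inversion, the coefficient of a given monomial in $f_i$ is a signed sum of the values of $f_i$ at no more than $2^D$ Boolean points, and these points do not depend on $i$. The Cauchy--Schwarz inequality now gives $\sum_i\|f_i\|^2\le\Gamma A$.

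Admissible points give Boolean assignments, so we may apply $L$ to~\eqref{eq:cube}. By Lemma~\ref{lem:functional},
\[ 1=-\sum_iL(f_i^2)-\sum_CL(g_C\widetilde C)\le\Gamma\theta_h\Bigl(\sum_i\|f_i\|^2+\sum_C\|g_C\|\Bigr)\le\Gamma\theta_hA. \]
Thus $\log A\ge2^h-p^{O(1)}$. Since $h>p/2$, this is at least $2^{h-1}$ for large $p$.
\end{proof}

It remains to choose the parameters. In both theorems we take $k:=\lfloor(d-\kappa_0)/2\rfloor$, so that $F$ has a refutation of degree at most $d$ by Lemma~\ref{lem:upper}. We take $\kappa:=7(\kappa_0+2)$. Then $k\ge3d/7$ for all $d\ge\kappa$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $d\ge\kappa$, and let $D:=\lfloor n^{1/d}\rfloor$ and $p:=\lceil n^{1-3/d}\rceil$. For large $n$ we have $k\le\sqrt p$ and $D\le p$. By Lemma~\ref{lem:size}, the number of clauses is
\[ O\bigl(kn^{1-1/d}\log^2n+n^{8/d}\log^8n\bigr), \]
which is at most $n$ for large $n$. Moreover, $h\ge(p/2)^k\ge2^{-k}n^{k-3/2}$ and $k\ge(d-\kappa_0-1)/2$. Hence $h-1\ge n^{d/2-\kappa}$ for large $n$, and Lemma~\ref{lem:lower} gives the bound.
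\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:robust}]
Let $D:=\lfloor n^{1/9}\rfloor$ and $p:=\lceil\sqrt n\rceil$. Then $k\le n^{1/10}\le\sqrt p$ and $D\le p$. By Lemma~\ref{lem:size}, the number of clauses is $O(n^{8/9}\log^8n)$, which is at most $n$ for large $n$. Moreover,
\[ h-1\ge(\sqrt n/2)^k-1\ge n^{k/3}\ge n^{d/7}. \]
Lemma~\ref{lem:lower} gives the bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:monomials}]
We use XOR substitution and a random restriction, as in~\cite{BS}. Let $F$ be the formula from Theorem~\ref{thm:robust}. Replace each variable $x$ by the exclusive or of new variables $x',x''$. Replace each clause $C$ by the at most eight clauses that exclude the assignments to the new variables violating $C$. Call the result $F^\oplus$. Substituting $x'+x''-2x'x''$ for $x$ in the refutation of Lemma~\ref{lem:upper} gives a refutation of $F^\oplus$ of degree $O(d)$ with $n^{O(d)}$ monomials.

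Now take a refutation of $F^\oplus$ with at most $s:=2^{n^{1/10}}$ monomials. Independently for each $x$, pick one of $x',x''$ and a bit $b$ uniformly at random. Set the picked variable to $b$, and replace the other by $x$ if $b=0$ and by $1-x$ if $b=1$. Among the clause polynomials that come from $C$, exactly one turns into $\widetilde C$ and the others turn into $0$.

A monomial that meets at least $r:=\lceil3n^{1/10}\rceil$ of the pairs $\{x',x''\}$ survives with probability at most $(3/4)^r<1/s$. So some choice removes all such monomials. After making the $f_i$ and $g_C$ multilinear, we obtain a refutation of $F$ of degree at most $2r+3\le n^{1/9}$. Each surviving monomial has become a product of literals, whose multilinear form has coefficients in $\{0,1,-1\}$. By Lemma~\ref{lem:lower}, the original refutation therefore has a coefficient of absolute value at least $2^{2^{n^{d/7}}}/s$. Writing it down takes $2^{\Omega(n^{d/7})}$ bits.
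\end{proof}

\section{Conclusion}

We have shown that, in the worst case, the coefficients of a degree-$d$ SoS refutation need $2^{n^{\Theta(d)}}$ digits, already for 3-CNF formulas. Lemma~\ref{lem:functional} also has a numerical reading. The degree-$d$ moment relaxation of our formulas is infeasible, yet it has a point that violates the constraints only beyond the first $2^{n^{d/2-O(1)}}$ digits.

Two questions remain. The first is whether the correct exponent of $n$ is close to $d/2$ or to $d$. The second concerns other proof systems. Our short refutation extracts $h$ equations from the vanishing of the sum of their squares, and this step is not available in Sherali--Adams or in polynomial calculus over the rationals. We do not know whether the coefficients in these systems also come close to their general upper bounds.

\begin{thebibliography}{99}

\bibitem{BS} E.~Ben-Sasson. Size-space tradeoffs for resolution. \emph{SIAM Journal on Computing} 38(6), 2009.

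\bibitem{BMV} A.~Bortolotti, M.~Mastrolilli, and L.~F. Vargas. On the degree automatability of sum-of-squares proofs. arXiv:2504.17756, 2025.

\bibitem{RFJNP} S.~F. de~Rezende, N.~Fleming, D.~A. Janett, J.~Nordstr\"om, and S.~Pang. Truly supercritical trade-offs for resolution, cutting planes, monotone circuits, and Weisfeiler--Leman. \emph{STOC} 2025. arXiv:2411.14267.

\bibitem{FKP} N.~Fleming, P.~Kothari, and T.~Pitassi. Semialgebraic proofs and efficient algorithm design. \emph{Foundations and Trends in Theoretical Computer Science} 14(1--2), 2019.

\bibitem{GHJ} M.~G\"o\"os, A.~Hollender, S.~Jain, G.~Maystre, W.~Pires, R.~Robere, and R.~Tao. Separations in proof complexity and TFNP. \emph{FOCS} 2022. arXiv:2205.02168.

\bibitem{GMRS} M.~G\"o\"os, G.~Maystre, K.~Risse, and D.~Sokolov. Supercritical tradeoffs for monotone circuits. \emph{STOC} 2025. arXiv:2411.14268.

\bibitem{Gri} D.~Grigoriev. Complexity of Positivstellensatz proofs for the knapsack. \emph{Computational Complexity} 10(2), 2001.

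\bibitem{GLNS} M.~Grohe, M.~Lichter, D.~Neuen, and P.~Schweitzer. Compressing CFI graphs and lower bounds for the Weisfeiler--Leman refinements. \emph{Journal of the ACM}, 2025.

\bibitem{Hak} T.~Hakoniemi. Monomial-size vs.\ bit-complexity in Sums-of-Squares and Polynomial Calculus. \emph{LICS} 2021. arXiv:2105.07525.

\bibitem{LPWY} T.~Lee, A.~Prakash, R.~de~Wolf, and H.~Yuen. On the sum-of-squares degree of symmetric quadratic functions. \emph{CCC} 2016.

\bibitem{LV} M.~Lichter and H.~Vinall-Smeeth. An almost-tight size lower bound for bounded treewidth homomorphism-distinguishability. arXiv:2611.03579, 2026.

\bibitem{MP} M.~Minsky and S.~Papert. \emph{Perceptrons}. MIT Press, 1969.

\bibitem{OD} R.~O'Donnell. SOS is not obviously automatizable, even approximately. \emph{ITCS} 2017.

\bibitem{PK} L.~Porkolab and L.~Khachiyan. On the complexity of semidefinite programs. \emph{Journal of Global Optimization} 10(4), 1997.

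\bibitem{Pot} A.~Potechin. Sum of squares lower bounds from symmetry and a good story. \emph{ITCS} 2019.

\bibitem{RW} P.~Raghavendra and B.~Weitz. On the bit complexity of sum-of-squares proofs. \emph{ICALP} 2017. arXiv:1702.05139.

\bibitem{Raz} A.~Razborov. A new kind of tradeoffs in propositional proof complexity. \emph{Journal of the ACM} 63(2), 2016.

\end{thebibliography}

\end{document}
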